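\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\newcommand{\pow}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\core}{\mathfrak{C}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\HC}{\mathrm{HC}}
\DeclareMathOperator{\p}{p}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\cf}{cf}

\begin{document}

\title{The consistency strength of the perfect set property for universally Baire sets in all generic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
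We prove that a proper class of Woodin cardinals is equiconsistent with the statement that, in every set-generic extension, all universally Baire sets of reals have the perfect set property. The same holds for determinacy of the universally Baire sets in every set-generic extension, and for two-step generic absoluteness with universally Baire predicates. The lower bounds are obtained in ZFC, with no background large cardinal hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

Let $\theta$ be an infinite cardinal. A set $A\subset\omega^\omega$ is \emph{$\theta$-Baire} if there are trees $T$ and $S$ on $\omega\times\Ord$ such that $A=\p[T]$ and $\Col(\omega,\theta)$ forces $\p[S]$ to be the complement of $\p[T]$. It is \emph{universally Baire} if it is $\theta$-Baire for all $\theta$ (Feng, Magidor and Woodin \cite{FMW}). Evaluating $\p[T]$ in a generic extension $V[G]$, for large enough $\theta$, gives the canonical extension $A^{V[G]}$. Unless we say otherwise, generic extensions are set-generic, and $V$ counts as one of them.

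The structure theory of these sets is normally developed from a proper class of Woodin cardinals. Under that hypothesis, theorems of Martin, Steel and Woodin show that every universally Baire set $A$ is determined, that $L(A,\R)$ satisfies AD, and that forcing cannot change the theory of $L(A,\R)$; see \cite{Lar,DMT}. The hypothesis survives set forcing, so these conclusions hold in every generic extension.

Schindler and Wilson \cite{SW} measured the strength of one of the simplest consequences of this theory, the perfect set property for universally Baire sets. It is equiconsistent with a virtually Shelah cardinal, and such cardinals can exist in $L$. We show that the same property, when required in every generic extension, has the full strength of a proper class of Woodin cardinals.

The proof goes through a strengthening of the combinatorial statement in \cite[Theorem 1.2]{SW}. For $Z\prec H(\chi)$, let $\pi_Z:H_Z\to H(\chi)$ be the inverse of the transitive collapse.

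\begin{defn}\label{defn:capturing}
The \emph{capturing principle} says the following. Let $\mathcal S\subset\pow_{\omega_1}(X)$ be stationary and let $f:\mathcal S\to\omega^\omega$. Then for all sufficiently large $\theta$, and all sufficiently large regular $\chi$ (depending on $\theta$), there are stationarily many countable $Z\prec H(\chi)$ such that $Z\cap X\in\mathcal S$ and
\[f(Z\cap X)\in H_Z[g]\quad\text{for some $H_Z$-generic } g\subset\Col(\omega,\pi_Z^{-1}(\theta)).\]
\end{defn}

\begin{thm}\label{thm:main}
Over ZFC, the following statements have the same consistency strength.
\begin{enumerate}
\item\label{it:woodin} There is a proper class of Woodin cardinals.
\item\label{it:det} In every generic extension, all universally Baire sets are determined.
\item\label{it:LM} In every generic extension, if $A$ is universally Baire then all sets of reals in $L(A,\R)$ are Lebesgue measurable.
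\item\label{it:abs} Whenever $V[G]\subset V[G][K]$ are successive generic extensions and $A$ is universally Baire in $V[G]$,
\[(\HC^{V[G]};\in,A)\prec(\HC^{V[G][K]};\in,A^{V[G][K]}).\]
\item\label{it:psp} In every generic extension, all universally Baire sets have the perfect set property.
\item\label{it:capt} In every generic extension, the capturing principle holds.
\end{enumerate}
\end{thm}

Statement \ref{it:woodin} implies statements \ref{it:det}--\ref{it:abs} by the theorems quoted above. Each of these implies statement \ref{it:psp}, which we will show is equivalent to statement \ref{it:capt}. Most of the paper is devoted to the remaining direction.

\begin{thm}\label{thm:lower}
Assume that in every generic extension all universally Baire sets have the perfect set property. Then some class-generic extension with the same reals has an inner model with a proper class of Woodin cardinals. Moreover, $L(\R)\models\mathrm{AD}$ in every generic extension of $V$.
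\end{thm}

The class forcing is used only to arrange global choice and some instances of GCH.

The closest earlier result is due to Woodin and, independently, Steel \cite{St02}. If $\Omega$ is measurable and no forcing in $V_\Omega$ gives $L(\R)$ an uncountable sequence of distinct reals, then there is an iterable model with infinitely many Woodin cardinals. At a lower level, projective generic absoluteness is equiconsistent with infinitely many strong cardinals, by Woodin and Hauser \cite{Hau}. At a higher level, Sargsyan and Trang \cite{ST} computed the strength of Sealing over a base theory that already contains a proper class of Woodin cardinals. Their Weak Sealing implies statement \ref{it:abs}, so Theorem \ref{thm:lower} gives a lower bound for it over ZFC alone.

Besides basic fine structure and comparison, we use the iterability of certified $K^c$ constructions, due to Mitchell and Schindler \cite{MS}, Andretta, Neeman and Steel \cite{ANS}, and Jensen, Schimmerling, Schindler and Steel \cite{JSSS}. Several other ideas are borrowed. Thick hulls and the set $\Def(W)$ come from Steel \cite{CMIP} and Jensen and Steel \cite{JS}, and Lemma \ref{lem:def} follows the pattern of their proofs that $\Def(W)$ is large. Iterating a mouse into a background construction, and using high certificates to obtain iterability in generic extensions, are established methods; compare \cite{St02}. Lemma \ref{lem:missing} is a maximality argument of the kind found in Schimmerling and Steel \cite{SS}. The new ingredients are the capturing principle, the stable constructions of Section \ref{sec:constructions}, and a notion of thickness based on the first level missing from a hull. They let us do without a measurable cardinal, a covering lemma, or a core model induction.

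Section \ref{sec:thin} contains the descriptive set theory. In Section \ref{sec:constructions} we either find the required inner model or reach a construction that cannot be continued to produce another lasting Woodin cardinal. Sections \ref{sec:weasels} and \ref{sec:thick} develop core model theory in the second case. In Section \ref{sec:proof} we show that this case contradicts the capturing principle.

\section{Thin sets and the capturing principle}\label{sec:thin}

A set of reals is \emph{thin} if it has no perfect subset. By \cite[Lemma 4.1]{SW}, a universally Baire set $A$ is thin if and only if $A^{V[G]}=A$ in every generic extension, and in that case $A$ has a universally Baire wellordering.

\begin{prop}\label{prop:easy}
Each of statements \ref{it:det}, \ref{it:LM} and \ref{it:abs} implies statement \ref{it:psp}.
\end{prop}
\begin{proof}
Suppose that $A$ is an uncountable thin universally Baire set in some generic extension. The perfect set game for $A$ has a universally Baire payoff and is not determined. If $B$ is a universally Baire set coding a wellordering of $A$, then $L(B,\R)$ satisfies DC and has an uncountable sequence of distinct reals, so it has a nonmeasurable set by Shelah \cite[Theorem 5.1B]{She}. Finally, collapsing $A$ makes its canonical extension countable, which is a first-order statement about $(\HC;\in,A)$.
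\end{proof}

The next proof extends the argument of \cite[Lemma 5.3]{SW}.

\begin{prop}\label{prop:capturing}
Statements \ref{it:psp} and \ref{it:capt} are equivalent.
\end{prop}
\begin{proof}
Assume the capturing principle and suppose that $A$ is uncountable, thin and universally Baire. For countable $\sigma\subset A$ choose $f(\sigma)\in A\setminus\sigma$. Take $\theta$, $Z$ and $g$ as in Definition \ref{defn:capturing}, with $Z$ containing trees $T,S$ witnessing that $A$ is $\theta$-Baire. The real $x=f(Z\cap A)$ is not in the projection of $\pi_Z^{-1}(S)$, because that tree embeds into $S$. So $H_Z[g]$ puts $x$ in the canonical extension of $\pi_Z^{-1}(A)$. By thinness $x\in Z\cap A$, a contradiction.

Conversely, suppose that the capturing principle fails for $X,\mathcal S,f$ in a generic extension, which we rename $V$. Then $X$ is uncountable. If the conclusion of Definition \ref{defn:capturing} holds for one $\theta$ and one large $\chi$, it persists to larger $\theta$ and $\chi$. So for every $\theta$ and all large $\chi$ it fails on a club.

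Let $\mathbb Q$ be the usual poset adding a continuous increasing chain $\langle\sigma_\iota:\iota<\omega_1\rangle$ of members of $\mathcal S$ with union $X$. It adds no countable sequences. In the extension $V[G]$, choose reals $x_\iota$ such that $x_\iota$ codes a wellordering of type $\iota$ together with $f(\sigma_{\iota'})$ for all $\iota'\le\iota$. We show that the uncountable set $B=\{x_\iota:\iota<\omega_1\}$ is thin and universally Baire.

Fix $\theta\ge|\mathbb Q|$ and a large $\chi$. Club many countable $Z'\prec H(\chi)^{V[G]}$ have the form $Z[G]$, where $Z=Z'\cap V$ is in the club of failures and $Z\cap X=\sigma_\alpha$ for $\alpha=Z\cap\omega_1$. Let $g$ be generic over $H_{Z'}$ for the collapse of the preimage of $\theta$. By absorption, $H_{Z'}[g]$ is also a generic extension of $H_Z$ by that collapse. It therefore omits $f(\sigma_\alpha)$, and with it every $x_\iota$ for $\iota\ge\alpha$. Thus
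\begin{equation}\label{eq:correct}
B\cap H_{Z'}[g]=B\cap Z'.
\end{equation}
Fix a function $F$ such that all countable sets closed under $F$ are in this club. Let $S$ be the tree of attempts to build a real $x$, a countable set $Z'$ closed under $F$, a filter $g$ on $\Col(\omega,\theta)\cap Z'$ meeting the dense sets in $Z'$, a name in $Z'$ that $g$ evaluates as $x$, and witnesses that $x$ differs from every member of $B\cap Z'$.

By \eqref{eq:correct} and absoluteness of wellfoundedness, $\p[S]$ is disjoint from $B$ in every extension. In a $\Col(\omega,\theta)$-extension, every real $x\notin B$ is in $\p[S]$: let $g$ be the generic filter and let $Z'$ contain $\theta$ as a subset and a name for $x$ as an element. There is also a trivial tree projecting to $B$ in every extension. So $B$ is universally Baire and acquires no new elements. Hence statement \ref{it:psp} fails.
\end{proof}

Call $\theta$ \emph{suitable} if the cardinal $\Omega=(2^\theta)^+$ satisfies $2^{<\Omega}=\Omega$.

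\begin{lem}\label{lem:prepare}
If statement \ref{it:psp} holds, then it holds in a class-generic extension that has global choice and a proper class of suitable cardinals. The forcing can be made as highly closed as we like.
\end{lem}
\begin{proof}
Force with the set-support product of the posets $\mathrm{Add}((2^{\theta_\iota})^+,1)$ for $\iota\in\Ord$, where $\theta_\iota$ is chosen as follows. Let $\mathbb P_\iota$ be the product of the earlier factors. For every $\mathbb P_\iota$-name $\dot{\mathbb Q}$ for a poset, of rank less than $\iota$, we require that $\mathbb P_\iota*\dot{\mathbb Q}$ has size at most $\theta_\iota$ and forces that all $\theta_\iota$-Baire sets have the perfect set property. We also require $\theta_\iota\ge|\mathbb P_\iota|$. All large enough cardinals satisfy this, by statement \ref{it:psp} and Replacement.

Each $\theta_\iota$ is suitable in the extension $V[G]$. A set-generic extension $V[G][K]$ is an extension of some $V[G_\iota][K]$ of the kind just considered. By Easton's lemma it has no new subsets of $2^{\theta_\iota}$. Trees witnessing that a set is $\theta_\iota$-Baire can be taken on $\omega\times 2^{\theta_\iota}$. So a universally Baire set of $V[G][K]$ is $\theta_\iota$-Baire in $V[G_\iota][K]$, and has the perfect set property. Global choice can then be forced without adding sets.
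\end{proof}

Until the end of Section \ref{sec:thick} we assume global choice and a proper class of suitable cardinals.

\section{Certified constructions}\label{sec:constructions}

Premice have Jensen indexing, as in \cite{JSSS,Zem}. We write $o(M)$, $\rho(M)$ and $\core(M)$ for the height, ultimate projectum and core of $M$, and $J(M)$ for the next level above $M$. The initial segment of height $\nu$ is $M|\nu$, and $M\|\nu$ is its passive part. For an extender $E$, the image of its critical point is $\lambda(E)$. A cardinal is \emph{measurable in $M$} if it is the critical point of a total extender on the sequence of $M$.

Iteration trees are normal unless they are called linear iterations. A branch \emph{drops} if it truncates, or if it applies an extender whose critical point is at least the projectum of the model. If the root is sound, the last model of a dropping branch is unsound and its core is an initial segment of an earlier model. In a tree on a phalanx $(W,M,\varepsilon)$, the first extender is taken from $M$, and extenders with critical point below $\varepsilon$ are applied to $W$.

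A countable premouse is \emph{iterable} if it is $(\omega_1,\omega_1+1)$-iterable. A premouse is \emph{countably iterable} if its countable elementary substructures are iterable. A countable phalanx is iterable if it has an $(\omega_1+1)$-strategy whose countable models are iterable.

Call a premouse \emph{small} if none of its active levels satisfies that the critical point of its top extender is a limit of Woodin cardinals. Small premice are domestic in the sense of \cite{ANS}. They are also tame: if $\delta$ is Woodin in a level, no extender of that level with index above $\delta$ has critical point at most $\delta$. An active small premouse with top extender $F$ projects below $\lambda(F)$, since otherwise the fragments of $F$ would make its critical point Woodin.

Let $N$ be passive of height $\delta$ with no largest cardinal. A \emph{$Q$-structure} for $N$ is a small $\delta$-sound premouse $Q\trianglerighteq N$ such that $\rho(Q)<\delta$ or $\delta$ is not Woodin in $J(Q)$, and no proper initial segment of $Q$ extending $N$ has this property.

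We use the condensation lemma and the following standard facts; see \cite{Out,Zem}.

\begin{enumerate}
\item[(F1)] Extenders used on opposite sides of a coiteration are incompatible. Consequently, if both main branches drop, their last models are distinct.

\item[(F2)] $N$ has at most one countably iterable $Q$-structure. If $N$ is the common part of a tree and $Q$ is a $Q$-structure for $N$, then at most one cofinal branch has a model extending $Q$.

\item[(F3)] Let $\gamma$ be regular and let $\T$ have length $\gamma+1$ and use only indices below $\gamma$. Say that $\T$ \emph{overflows} if a final segment of its main branch maps some smaller ordinal to $\gamma$. This happens, for instance, if the last model has height at least $\gamma$ and the earlier models on a final segment of the branch have size less than $\gamma$. Suppose that $\T$ overflows, $\T\in Y\prec H(\gamma^+)$, and $\alpha=Y\cap\gamma\in\gamma$. Then $\alpha$ is on the main branch, the extender $E$ applied there has critical point $\alpha$, and every $A\subset\alpha$ in the last model satisfies
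\[A\in H_Y\quad\text{and}\quad E(A)=\pi_Y(A)\cap\lambda(E).\]
This is the reflection argument by which comparisons terminate. It applies equally to linear iterations with increasing critical points.

\item[(F4)] If an extender with critical point $\mu$ is applied to $M_\zeta$ without truncation, then $\mu$ is measurable in $M_\zeta$. The exception is an extender applied to the first model of a phalanx.
\end{enumerate}

For (F4), one shows by induction on $\iota\ge\zeta$ that if $M_\iota$ has an extender with critical point $\mu$ measuring $\pow(\mu)\cap M_\zeta$, then so does $M_\zeta$. If it is not the top extender, condensation gives one indexed below $\mu^{++}$, where the models agree. If it is the top extender, the final part of the branch to $M_\iota$ has critical points above $\mu$, and we pull it back.

\begin{defn}
Let $M$ have top extender $F$ with critical point $\alpha$. A \emph{certificate} for $F$ is an elementary embedding $\pi:H\to H(\gamma^+)$ with critical point $\alpha$ such that
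\begin{itemize}
\item $\gamma=\pi(\alpha)\ge o(M)$ is regular and $2^{<\gamma}=\gamma$;
\item $H$ is transitive, is closed under $\omega$-sequences, and includes $M\|\alpha^{+M}$;
\item $F(A)=\pi(A)\cap\lambda(F)$ for all $A\in\pow(\alpha)\cap M$.
\end{itemize}
The certificate is \emph{$\tau$-closed} if $\alpha>\tau$ and $H$ is closed under $\tau$-sequences.

A \emph{construction} is a sequence of premice $N_\xi$, its \emph{stages}, beginning with $V_\omega$. At a limit, $N_\xi$ is the passive $\liminf$ of the earlier stages. Each $N_{\xi+1}$ is $J(\core(N_\xi))$, except that for limit $\xi$ it may instead be a premouse $(N_\xi,F)$ where $F$ has a certificate.
\end{defn}

An extender with a certificate is \emph{certified by a collapse} in the terminology of \cite{MS,JSSS}. A construction is allowed to pass over such an extender. A premouse is \emph{realizable} in a construction if it has a weak $k$-embedding into the $k$-th core of a stage, for the relevant degree $k$.

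\begin{thm}[\cite{ANS,MS}; see {\cite[\S2]{JSSS}}]\label{thm:iter}
Let $\C$ be a construction whose stages are domestic. Then their cores exist and are countably iterable, so countable realizable premice are iterable. If a countable premouse embeds elementarily into the core of a stage, then every countable putative tree on it has a realizable last model or a maximal branch with a realizable model.
\end{thm}

As usual, this holds also for constructions over a countable transitive set. We need one more standard property of constructions.

\begin{enumerate}
\item[(F5)] Suppose that $\lambda$ is a cardinal of a limit stage $N$, and $\nu$ is a limit of heights of levels of $N$ with projectum $\lambda$. Then $N\|\nu$ is a limit stage, and no stage from there up to $N$ projects below $\lambda$.
\end{enumerate}

If some construction has a stage that is not small, consider the first one. Its top extender is countably complete, and its critical point is a limit of Woodin cardinals. Iterating this extender through the ordinals leaves behind an inner model with a proper class of Woodin cardinals. \emph{We assume from now on that all stages of all constructions are small.}

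\begin{defn}
An \emph{$\eta$-extension} of a construction $\C$ is an end extension in which all newly added extenders have critical point greater than $\eta$. Let $\C$ end with a limit stage (or the initial stage) $N$. We call $\C$ \emph{$\eta$-stable} if, in every $\eta$-extension, all stages from $N$ onward have projectum at least $o(N)$.
\end{defn}

If $\C$ is $\eta$-stable, then $N$ is a cardinal initial segment of all later stages of any $\eta$-extension. Stability persists when $\eta$ is increased. The limit of a chain of $\eta$-stable constructions, each an $\eta$-extension of the earlier ones, is $\eta$-stable.

\begin{lem}\label{lem:next}
If $\C$ is $\eta$-stable and its last stage has height $\lambda$, then $\C$ has an $\eta$-stable $\eta$-extension whose last stage has largest cardinal $\lambda$.
\end{lem}
\begin{proof}
As long as possible, pass to an $\eta$-extension reaching a further stage with projectum $\lambda$, and then take $\omega$ more steps without adding extenders. The last stage of $\C$ serves as the first such stage. Take limits at limit rounds. After each round the last stage has largest cardinal $\lambda$, and these stages form a strictly increasing chain of initial segments. A core with projectum $\lambda$ has size $|\lambda|$, so the process stops after at most $|\lambda|^+$ rounds. At that point no further stage can project to $\lambda$ or below. The last stage has no cardinals above $\lambda$, so the construction is $\eta$-stable.
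\end{proof}

A \emph{base} is a construction whose last stage $P$ has a largest cardinal and which is $o(P)$-stable. Bases exist by Lemma \ref{lem:next}.

\begin{prop}\label{prop:dichotomy}
Either there is an inner model with a proper class of Woodin cardinals, or there is a base $\C_0$, with last stage $P$ of height $\eta$, such that
\begin{enumerate}
\item[$(\dagger)$] no $\eta$-stable $\eta$-extension of $\C_0$ has a Woodin cardinal greater than $\eta$ in its last stage.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $(\dagger)$ fails for every base. Build a chain of bases of length $\Ord$. Given a base of height $\eta$, take an $\eta$-extension witnessing the failure of $(\dagger)$ and apply Lemma \ref{lem:next}. At a limit, take the limit construction, which is stable relative to its height, and apply Lemma \ref{lem:next}. The last stage of each base is a cardinal initial segment of the last stages of all later ones, so its Woodin cardinals remain Woodin. The union of these stages is the required model.
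\end{proof}

\emph{Until the end of Section \ref{sec:thick}, fix $\C_0$, $P$ and $\eta$ satisfying $(\dagger)$.} In all stages of $\eta$-extensions of $\C_0$ beyond $P$, and in their cores, $\eta$ is a successor cardinal that no extender overlaps. We regard these structures, and all premice below, as premice over $P$. In particular, trees use only extenders above $\eta$.

\begin{lem}\label{lem:Q}
Let $N$ be a limit stage, of height $\delta>\eta$ and with no largest cardinal, in an $\eta$-extension of $\C_0$. Then $N$ has a countably iterable $Q$-structure.
\end{lem}
\begin{proof}
If the construction up to $N$ is $\eta$-stable, apply Lemma \ref{lem:next}. By $(\dagger)$, $\delta$ is not Woodin in the resulting stage, so a level of that stage is a $Q$-structure. Otherwise some $\eta$-extension has a first stage $N'$, from $N$ onward, with $\rho(N')<\delta$. Then $N\trianglelefteq N'$, and the core of $N'$ above $\delta$ has an initial segment that is a $Q$-structure. Theorem \ref{thm:iter} gives countable iterability in both cases.
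\end{proof}

\section{Weasels and generic comparison}\label{sec:weasels}

Fix a suitable $\theta>\eta$ and let $\Omega=(2^\theta)^+$, so that $|\xi|^\theta<\Omega$ for all $\xi<\Omega$. Let $\mathcal Y$ be the set of $Y\prec H(\Omega^+)$ that have size less than $\Omega$, are closed under $\theta$-sequences, and satisfy $\alpha_Y:=Y\cap\Omega\in\Omega$. A property holds for \emph{almost all} $Y$ if it holds for all $Y\in\mathcal Y$ containing some fixed parameter. We write $\alpha$ for $\alpha_Y$ when $Y$ is clear. The notation $V[g]$ refers to an extension by $\Col(\omega,\theta)$.

It will be convenient for a weasel to carry its own $Q$-structure.

\begin{defn}
A \emph{weasel} is a small sound premouse $W$ with $\rho(W)=\Omega$ and no Woodin cardinals in the interval $(\eta,\Omega)$, such that either
\begin{enumerate}
\item[(i)] $W$ is passive of height $\Omega$ and has a largest cardinal, whose cofinality in $W$ is not measurable in $W$; or
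\item[(ii)] $W\|\Omega$ has no largest cardinal and $W$ is a $Q$-structure for $W\|\Omega$.
\end{enumerate}
An elementary embedding $\sigma:W\to W'$ of weasels is \emph{admissible} if it is continuous at every ordinal below $\Omega$ whose cofinality in $W$ is greater than $\theta$ and not measurable in $W$. A branch is \emph{proper} if its root is a weasel, it does not drop, and its embedding maps $\Omega$ into $\Omega$.
\end{defn}

Admissible embeddings are closed under composition. Two countably iterable weasels that agree below $\Omega$ are equal, by (F2). If a premouse of height $\Omega$ in $V$ has a largest cardinal $\gamma$, then its cofinality there exceeds $\theta$, because the premouse has $\Omega$ many functions from that cofinality into $\gamma$. Ultrapowers of weasels with critical point below $\Omega$ use all definable functions, so their embeddings are fully elementary.

\begin{lem}\label{lem:proper}
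In $V$ or $V[g]$, consider a tree or linear iteration using only indices below $\Omega$, on a weasel $W\in V$ or on a phalanx $(W,M,\varepsilon)$ with $\varepsilon\le\theta$. Assume that $M$ is a weasel in $V$ or has size less than $\Omega$. A nondropping branch of length less than $\Omega$ whose root is a weasel is proper. The embedding along a proper branch is admissible. If the last model has height at least $\Omega$, then the main branch is proper or the tree overflows.
\end{lem}
\begin{proof}
By (F4), each critical point on a nondropping branch is measurable in the model to which it is applied, or is below $\theta$. This gives the continuity required for admissibility.

Consider one ultrapower along such a branch. In case (ii), for each $\xi<\Omega$ the model has fewer than $\Omega$ functions from the critical point into $\xi$, so the image of $\xi$ is below $\Omega$. In case (i) the same is true for $\xi$ below the largest cardinal $\gamma$. The embedding is continuous at $\gamma$, and the remaining ordinals have cardinality $\gamma$ in the model. Since $\Omega$ is regular, direct limits of length less than $\Omega$ cause no difficulty. After a drop, all models before stage $\Omega$ have size less than $\Omega$. The last assertion follows.
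\end{proof}

\begin{lem}\label{lem:exists}
There is a countably iterable weasel $W$ such that $\pow(\alpha)\cap W\not\subset H_Y$ for almost all $Y$.
\end{lem}
\begin{proof}
Using Lemma \ref{lem:next}, build a continuous chain of $\eta$-stable $\eta$-extensions of $\C_0$ whose last stages run through the cardinal initial segments of a premouse of height greater than $\Omega$. Let $N$ be the one of height $\Omega$. By $(\dagger)$ it has no Woodin cardinals above $\eta$.

Suppose that $N$ has a largest cardinal $\gamma$. If $\mu=\cf^N(\gamma)$ is not measurable in $N$, let $W=N$. Otherwise let $E$ be the first total extender of $N$ with critical point $\mu$, and let $W=\Ult(N,E)\|\Omega$. In this ultrapower $\gamma$ is a cardinal of cofinality $\mu$, and $\mu$ is not measurable. The successor of $\gamma$ there is $\Omega$: each wellordering of $\gamma$ in $N$ embeds into the restriction of its image to $\gamma$, and the ultrapower has no new subsets of $\gamma$. So $W$ is a weasel of type (i). It has a subset of $\alpha$ coding a collapse of $\alpha$, and this set is not in $H_Y$.

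Now suppose that $N$ has no largest cardinal. By $(\dagger)$, the next member of the chain has a level $W$ that is a $Q$-structure for $N$. By stability, $\rho(W)=\Omega$. Assume toward a contradiction that $N\in Y\in\mathcal Y$ and $\pow(\alpha)\cap N\subset H_Y$, and write $\pi=\pi_Y$.

Let $\lambda>\alpha$ be the least ordinal closed under $\pi(f)$ for all $f:[\alpha]^{<\omega}\to\alpha$ in $N$. Then $\lambda<\Omega$, and $\lambda$ is a limit cardinal of $N$. Put $F(A)=\pi(A)\cap\lambda$ for $A\in\pow(\alpha)\cap N$.

Let $R\lhd N$ have projectum $\alpha$. Then $R\in H_Y$, and $\pi(R)$ is countably iterable because $Y$ is countably closed. The Skolem hull of $\lambda$ in $\pi(R)$ meets $\Omega$ in $\lambda$. By condensation, it collapses to a level of $N$ with projectum $\lambda$. The union of these levels, as $R$ varies, is $\Ult(N\|\alpha^{+N},F)$. So this ultrapower is $N\|\nu$ for some $\nu$ as in (F5).

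By the minimality of $\lambda$, no proper initial segment of $F$ is whole. Hence $(N\|\nu,F)$ is a premouse, and $\pi$ is a certificate for $F$. By (F5), $N\|\nu$ is a limit stage following the stable stage $N\|\lambda$. Cut the construction there and add $F$. This is an $\eta$-extension, and the new stage projects below $\lambda$ because it is small. This contradicts stability.
\end{proof}

For a tree on a weasel, the model of any cofinal wellfounded branch has an initial segment that is a $Q$-structure for the common part. Indeed, either the branch drops, or the height of the common part is at most the image of $\Omega$. A tree is \emph{guided} if at each limit stage this $Q$-structure is countably iterable.

A guided tree on a countably iterable weasel has wellfounded, countably iterable models. If it has limit length and its common part has a countably iterable $Q$-structure, then it has a guided cofinal branch. This is the usual reflection argument. In a countable hull, the tree follows the strategy of the collapsed weasel, by (F2). The branch chosen next by that strategy is the unique one whose model extends the collapsed $Q$-structure. It therefore belongs to every collapse extension of the hull in which the tree is countable, and hence to the hull.

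\begin{lem}\label{lem:embed}
Let $W$ be a countably iterable weasel. There are an $\eta$-extension $\C$ of $\C_0$, all of whose new extenders have $\Omega$-closed certificates, and an elementary embedding of $W$ into the core of a stage of $\C$.
\end{lem}
\begin{proof}
Say that $W$ \emph{iterates past} $M$ if some guided tree on $W$, using only indices at most $o(M)$, has a last model with $M$ as an initial segment. This tree is unique, since it must always use the least disagreement with $M$. The trees for initial segments of $M$ are initial parts of it. We define $\C$ recursively, starting from $P\lhd W$.

Suppose that $W$ iterates past $N_\xi$. Then $\core(N_\xi)$ is an initial segment of a model of the tree. If it is that entire model, then the model is sound, so it is a nondropping iterate of $W$ and we are done. Otherwise put $N_{\xi+1}=J(\core(N_\xi))$. Then $W$ iterates past $N_{\xi+1}$.

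At a limit $\xi$, take the union of the trees for the proper initial segments of $N_\xi$. If it has limit length, its common part is $N_\xi$, and Lemma \ref{lem:Q} supplies a guided branch. In either case we obtain a last model $M$ with $M\|o(N_\xi)=N_\xi$. If $M|o(N_\xi)$ is passive, then $W$ iterates past $N_\xi$. Suppose that it has a top extender $F$. If $F$ has an $\Omega$-closed certificate, put $N_{\xi+1}=(N_\xi,F)$. If not, use $F$ in the tree. In these two cases $W$ iterates past $N_{\xi+1}$ and $N_\xi$ respectively, so the recursion continues.

Suppose that it never stops. Take a suitable $\theta'$ larger than $\Omega$ and the length of $\C_0$, and let $\gamma=(2^{\theta'})^+$. The stage $N_\gamma$ has height $\gamma$, so the tree $\T$ obtained at that stage has length $\gamma+1$ and overflows. Apply (F3) with a hull $Y$ of size less than $\gamma$ that is closed under $\Omega$-sequences. The extender $E$ applied at $Y\cap\gamma$ has the $\Omega$-closed certificate $\pi_Y$.

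The index $\nu$ of $E$ is the cardinal successor of $\lambda(E)$ in $N_\gamma$. By (F5), $N_\gamma\|\nu$ is a limit stage after which nothing projects below $\lambda(E)$. By uniqueness of the trees, $E$ was the extender considered at that stage, so we added it. The resulting stage projects below $\lambda(E)$, a contradiction.
\end{proof}

An $\Omega$-closed certificate lifts to a certificate in any extension by a poset of size at most $\Omega$. If such an extension makes $\eta$ countable, Theorem \ref{thm:iter} applies there to $\C$ as a construction over $P$. In particular, $W$ is countably iterable there.

A \emph{complete coiteration} of $(W,M,\varepsilon)$ with $W$ is a pair of trees $(\T,\U)$ with wellfounded models, formed by iterating away least disagreements until one last model is an initial segment of the other or they agree below $\Omega$. We also require that the last models be equal if both main branches are proper.

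\begin{lem}\label{lem:capture}
Let $W$ and $\C$ be as in Lemma \ref{lem:embed}. Let $V_1$ be $V$, or an extension by $\Col(\omega,\mu)$ where $\eta\le\mu\le\theta$. In $V_1$, let $Z\prec H(\chi)$ be countable, where $\chi$ is large and $Z$ contains $W$, $\C$ and $\theta$. Use bars for preimages under $\pi_Z$, and let $g\subset\Col(\omega,\bar\theta)$ be $H_Z$-generic. Suppose that the phalanx $\Phi=(\bar W,M,\varepsilon)\in H_Z[g]$ is iterable in $V_1$, and that $M$ is either a weasel in the sense of $H_Z$ or a small sound premouse with projectum $\varepsilon$. Then $H_Z[g]$ has a complete coiteration of $\Phi$ with $\bar W$.
\end{lem}
\begin{proof}
We build the coiteration in $V_1$, following the strategy of $\Phi$ on the side $\T$. By induction we check that it is uniformly definable in $H_Z[g]$ and that the models of $\U$ are iterable in $V_1$.

Let $h\in V_1$ be generic over $H_Z[g]$ for $\Col(\omega,\bar\Omega)$. In $H_Z[g][h]$, Theorem \ref{thm:iter} applies to $\bar\C$ and the putative tree $\U$ built so far. Composing with $\pi_Z$ shows that a premouse realizable in $\bar\C$ there is realizable in $\C$, and so is iterable in $V_1$. By (F2), a maximal branch with a realizable model must be cofinal, since otherwise it would be the branch already chosen at an earlier stage. There is at most one such branch, again by (F2).

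Thus at a successor step the new model is realizable. At a limit step there is a unique realizable branch. It does not depend on $h$, so it belongs to $H_Z[g]$ and is definable there by forcing.

At a limit stage of the coiteration, the current model of $\U$ has an initial segment $Q$ that is an iterable $Q$-structure for the common part. This is true whether or not $\U$ is eventually constant. If $\T$ needs a branch, its strategy chooses the unique cofinal branch whose model extends $Q$. By $\Sigma^1_1$ absoluteness this branch is in every $H_Z[g][h]$. So it too belongs to $H_Z[g]$ and is definable there.

The indices increase and are below $\bar\Omega$, so the process ends after at most $\bar\Omega$ steps. If both main branches are proper, their last models are iterable and agree below $\bar\Omega$. They are then equal by (F2).
\end{proof}

\section{Thick hulls}\label{sec:thick}

Let $W$ be a weasel and let $W\in Y\in\mathcal Y$. An \emph{$\alpha$-level} of $W$ is a level $R$ with $\rho(R)\le\alpha\le o(R)$. By soundness it is coded canonically by a subset of $\alpha$, and $R\in H_Y$ if and only if this code is in $H_Y$. Hence $\pow(\alpha)\cap W\not\subset H_Y$ if and only if some $\alpha$-level is missing from $H_Y$.

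In that case let $R_Y(W)$ be the first missing $\alpha$-level. Let $\beta_Y(W)$ be its $\alpha^+$, understood as its height if it has no cardinal above $\alpha$. Unless $R_Y(W)$ has height $\alpha$, the heights of the earlier $\alpha$-levels are cofinal in $\beta_Y(W)$.

\begin{lem}\label{lem:levels}
Let $\sigma:W\to W'$ be an elementary embedding of weasels, with $\sigma\in Y$.
\begin{enumerate}
\item If $R_Y(W)$ exists, then $\alpha$ and $\beta_Y(W)$ have cofinality greater than $\theta$ in $V$.
\item If $R_Y(W)$ exists, then so does $R_Y(W')$.
\item If $\sigma(\alpha)=\alpha$ and $R$ is an $\alpha$-level of $W$, then $R\in H_Y$ if and only if $\sigma(R)\in H_Y$.
\item If $\sigma$ is continuous at $\alpha$ and $\beta_Y(W)$, then $\sigma(R_Y(W))=R_Y(W')$.
\end{enumerate}
Parts (2)--(4) also hold for $\sigma$ and $W'$ in $V[g]$ with names in $Y$, using $H_Y[g]$ in place of $H_Y$. This replacement does not change $R_Y(W)$ for $W\in V$.
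\end{lem}
\begin{proof}
(1) The claim about $\alpha$ follows from the closure of $Y$. Suppose that $R=R_Y(W)$ has height greater than $\alpha$, and fix $k$ with $\rho_{k+1}(R)\le\alpha<\rho_k(R)$. Consider the $\Sigma_1$ theory of $\alpha$ and the standard parameter in the $k$-th reduct of $R$. It determines $R$. Bounding the witnesses expresses it as an increasing union of $\cf(\rho_k(R))$ sets in $\pow(\alpha)\cap R$, all of which are in $H_Y$. Since $H_Y$ is closed under $\theta$-sequences and omits $R$, this cofinality exceeds $\theta$. The corresponding partial Skolem hulls are bounded in $\beta_Y(W)$ and exhaust it. So $\beta_Y(W)$ has the same cofinality.

(2) and (3). The map $\sigma\restriction(W\|\alpha)$ belongs to $H_Y$. So for $A\in\pow(\alpha)\cap W$, if $\sigma(A)\cap\alpha\in H_Y$ then $A\in H_Y$. Conversely, suppose that $A\in H_Y$ and $\sigma(\alpha)=\alpha$. For $\xi<\alpha$, the set $A\cap\xi$ is fixed by $\pi_Y$, so it lies in $W\|\alpha$. Therefore $\sigma(A)=\bigcup_{\xi<\alpha}\sigma(A\cap\xi)$ is in $H_Y$. Apply these observations to the codes of levels.

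(4) Continuity gives $\sigma(\alpha)=\alpha$. By (3), $\sigma(R_Y(W))$ is missing from $H_Y$. By continuity at $\beta_Y(W)$, every earlier $\alpha$-level of $W'$ is an initial segment of $\sigma(R)$ for some $\alpha$-level $R\lhd R_Y(W)$. Such levels are in $H_Y$ by (3).

Finally, $\theta\subset Y$, so $Y[g]$ is an elementary substructure with the same ordinals as $Y$ and with collapse $H_Y[g]$. The same proofs apply to it. A set of ordinals in $V\cap H_Y[g]$ is decided by a single condition, and so belongs to $H_Y$.
\end{proof}

\begin{defn}
A weasel $W$ is \emph{large} if, for almost all $Y$, the level $R_Y(W)$ exists and the cofinalities of $\alpha_Y$ and $\beta_Y(W)$ in $W$ are not measurable in $W$. For large $W$, a substructure $X\prec W$ is \emph{thick} if $\eta+1\subset X$ and
\[\alpha_Y\in X\quad\text{and}\quad R_Y(W)\in X\quad\text{for almost all }Y.\]
Let $\Def(W)$ be the intersection of all thick substructures of $W$.
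\end{defn}

An intersection of fewer than $\Omega$ thick substructures is thick. Suppose that $X$ is thick, and let $\sigma:W_X\to W$ invert its collapse. Then $W_X$ is a weasel. For almost all $Y$ we have $\sigma(\alpha)=\alpha$, and Lemma \ref{lem:levels}(3) gives $\sigma(R_Y(W_X))=R_Y(W)$. It follows that $W_X$ is large and that $\sigma$ maps its thick substructures onto thick substructures of $W$.

\begin{lem}\label{lem:def}
For every cardinal $\kappa$ with $\eta<\kappa\le\theta$, there is a countably iterable large weasel $W$ with $\kappa\subset\Def(W)$.
\end{lem}
\begin{proof}
Begin with the weasel of Lemma \ref{lem:exists} and iterate it linearly. At each step, take the least measurable cardinal in $(\eta,\Omega)$ that has uncountable cofinality in $V$, and apply the first total extender with that critical point. This cardinal is not measurable in the ultrapower, so the critical points increase.

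The iteration cannot overflow. If it did, then by (F3) the critical points would contain a club in $\Omega$, and hence an ordinal of countable cofinality. So we end with a countably iterable weasel $W$ whose measurable cardinals in $(\eta,\Omega)$ all have countable cofinality in $V$. It is large by parts (1) and (2) of Lemma \ref{lem:levels}.

Put $D=\Def(W)\cap\Omega$. It suffices to find a thick $X$ whose first $\kappa$ ordinals are in $D$, since then $W_X$ is as required. Suppose that there is none. Define a decreasing sequence $\langle X_\xi:\xi<\Omega\rangle$ of thick substructures, taking intersections at limits. Let $b_\xi$ be the least ordinal in $X_\xi\setminus D$, and choose $X_{\xi+1}$ to omit $b_\xi$.

The ordinals $b_\xi$ increase, and each $D\cap b_\xi$ has order type less than $\kappa$. Thus $|D|\le\kappa$, and for all $\xi$ beyond some $\xi_0$ we have
\[X_\xi\cap b_\xi=D.\]
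Take $Y\in\mathcal Y$ containing $\xi_0$, $D$, these sequences, and a sequence of parameters witnessing the thickness of the $X_\xi$. Let $A\subset\alpha$ be the code of $R_Y(W)$. For $\xi_0<\xi<\alpha$ we have $A\in X_\xi$, and therefore $A\cap b_\xi\in X_\xi$.

Two distinct subsets of $b_\xi$ in $X_\xi$ differ at a point of $D$. So $A\cap b_\xi$ is the unique subset $B_\xi$ of $b_\xi$ in $X_\xi$ with $B_\xi\cap D=A\cap D$. But $A\cap D\in Y$, because $Y$ is closed under $\theta$-sequences. The partial function $\xi\mapsto B_\xi$ defined by this description is therefore in $Y$. Its collapse has $A$ as the union of its values. So $A\in H_Y$, a contradiction.
\end{proof}

For the rest of this section, fix $\kappa$ and $W$ as in Lemma \ref{lem:def}.

\begin{lem}\label{lem:agree}
In $V[g]$, any two admissible embeddings $i,j:W\to W'$ agree on $W\|\kappa$.
\end{lem}
\begin{proof}
For almost all $Y$, both embeddings are continuous at $\alpha_Y$ and $\beta_Y(W)$. By Lemma \ref{lem:levels}(4) they agree at $\alpha_Y$ and $R_Y(W)$. They also fix $\eta+1$ pointwise. So they agree on the thick substructure of $W$ generated by these elements. This substructure is in $V$, so it includes $\kappa$, and hence $W\|\kappa$.
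\end{proof}

\begin{lem}\label{lem:phalanx}
Work in $V[g]$. Let $\varepsilon\in(\eta,\kappa]$ be a cardinal of $W$, and let $M$ be small with $M|\varepsilon=W|\varepsilon$. Let $(\T,\U)$ be a complete coiteration of $(W,M,\varepsilon)$ with $W$.
\begin{enumerate}
\item If $M$ is sound and $\rho(M)=\varepsilon$, then $M\lhd W$.
\item Suppose that $M\in V$ is a weasel in which $\varepsilon$ is a cardinal, and $i:W\to M$ is admissible. Then both main branches are proper, the main branch of $\T$ has root $M$, and $i^\T\circ i$ agrees with $i^\U$ on $W\|\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
We treat the two cases together. Suppose first that one tree overflows. Then the last models agree below $\Omega$, and by (F3) their subsets of $\alpha$ belong to $H_Y[g]$ for almost all $Y$. The other main branch cannot be proper: $W$ would embed into its last model, contradicting Lemma \ref{lem:levels}(2). So both trees overflow. By (F3) the extenders applied at $\alpha$ are compatible, contradicting (F1). Thus each main branch is proper or has a last model of height less than $\Omega$.

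Suppose that the main branches are not both proper. Then one last model has height less than $\Omega$ and is an initial segment of the other. A last model of such height comes from a drop, unless it is $M$ itself in case (1). An unsound premouse is not a proper initial segment of any premouse. Together with (F1), this shows that we are in case (1), that $\T$ is trivial, and that $M$ is a proper initial segment of the last model of $\U$.

If $\U$ used an extender, its first index would be a cardinal of that last model in the interval $(\varepsilon,o(M)]$. This is impossible, since $M$ projects to $\varepsilon$. So $\U$ is trivial and $M\lhd W$.

Now suppose that both main branches are proper, so their last models are equal. If the main branch of $\T$ had root $W$, its embedding would have critical point less than $\varepsilon$. By Lemma \ref{lem:agree}, $i^\T$ and $i^\U$ would agree on the subsets of this critical point. The first extenders on the two branches would then be compatible, contradicting (F1). So the root is $M$, and we are in case (2). Lemma \ref{lem:agree} gives the remaining assertion.
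\end{proof}

We next show that $W$ has missing levels at $\kappa$, as well as at $\Omega$.

\begin{lem}\label{lem:missing}
Suppose that $\kappa$ is regular. Let $Y\prec H(\Omega^+)$ be closed under $\omega$-sequences, contain $W$ and $\kappa$, and satisfy $\eta<\alpha=Y\cap\kappa\in\kappa$. Then $\pow(\alpha)\cap W\not\subset H_Y$.
\end{lem}
\begin{proof}
Suppose otherwise, and write $\pi=\pi_Y$. Then $\alpha$ is regular in $W$, and $\kappa$ is a limit cardinal of $W$. Let $E$ be the $(\alpha,\kappa)$-extender over $W$ derived from $\pi$, and let $i:W\to M=\Ult(W,E)$.

We first check the iterability of countable hulls of $(W,M,\kappa)$. Take a countable elementary substructure of a large $H(\chi)$ containing these objects. Let $W_0,M_0,E_0,\kappa_0$ be their collapses, and let $\sigma_0$ be the inverse of the collapse. The restriction of $\sigma_0$ to $W_0$ witnesses that there is an elementary $\sigma:W_0\to W$ such that
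\[\sigma(a)\in\pi(\sigma_0(A))\quad\text{for all }(a,A)\in E_0.\]
The parameters of this statement belong to $Y$, by countable closure and our supposition. So there is such a $\sigma$ in $Y$. For this $\sigma$ we have $\sigma(a)\subset\alpha$, and hence $\sigma(a)\in\sigma_0(A)$, whenever $(a,A)\in E_0$. By \L o\'s's theorem,
\[\tau([a,f])=\sigma_0(f)(\sigma(a))\]
defines an elementary embedding $\tau:M_0\to W$. It agrees with $\sigma$ below $\kappa_0$. These two maps copy trees on $(W_0,M_0,\kappa_0)$ to normal trees on a countable elementary substructure of $W$. Thus $(W_0,M_0,\kappa_0)$ is iterable, and in particular $M$ is wellfounded.

Since $\alpha<\theta$ and $|\xi|^\theta<\Omega$ for $\xi<\Omega$, the model $M$ is a weasel and $i$ is admissible. Also $i(\alpha)=\kappa$ and $M|\kappa=W|\kappa$. By Lemma \ref{lem:capture} and elementarity, some $V[g]$ has a complete coiteration $(\T,\U)$ of $(W,M,\kappa)$ with $W$.

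Apply Lemma \ref{lem:phalanx}(2). The embedding $i^\T$ is the identity below $\kappa$. So $i^\U$ has critical point $\alpha$, and
\[i^\U(A)\cap\kappa=\pi(A)\quad\text{for all }A\in\pow(\alpha)\cap W.\]
The first extender on the main branch of $\U$ therefore extends $E$. All models of $\U$ have projectum at least $\kappa$ and have the same bounded subsets of $\kappa$ as $W$. Hence $E\restriction\xi\in W$ for every $\xi<\kappa$. These extenders witness that $\alpha$ is Shelah in $W\|\kappa$. So $\alpha$ is Woodin in $W$, contrary to the definition of a weasel.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:lower}}\label{sec:proof}

\begin{prop}\label{prop:final}
Assume that there is a proper class of suitable cardinals, that all stages of all constructions are small, and that $\C_0$, $P$ and $\eta$ satisfy $(\dagger)$. Let $\mu=2^{|\eta|}$. Then the capturing principle fails after forcing with $\Col(\omega,\mu)$.
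\end{prop}
\begin{proof}
Let $\kappa=\mu^+$. For each suitable $\theta\ge\kappa$, Lemma \ref{lem:def} gives a weasel $W_\theta$. There are only set many possibilities for $W_\theta\|\kappa$, so we may fix $N$ such that $W_\theta\|\kappa=N$ for unboundedly many $\theta$.

Let $X=H(\kappa^+)^V$. Let $\mathcal S$ be the set of $Y\prec X$ in $V$ of size $\mu$ such that $\mu\cup\{N\}\subset Y$ and
\[\pow(Y\cap\kappa)\cap N\not\subset H_Y.\]
Since $\mu^\omega=\mu$, Lemma \ref{lem:missing}, applied to any one of these weasels, shows that $\mathcal S$ is stationary in $\pow_\kappa(X)$. Let $V_1$ be an extension by $\Col(\omega,\mu)$. By the $\kappa$-chain condition, $\mathcal S$ is stationary in $\pow_{\omega_1}(X)$ there.

For $Y\in\mathcal S$, put $\alpha=Y\cap\kappa$ and $\varepsilon_Y=|\alpha|^N$. Choose a level $R_Y\lhd N$ of height at least $\alpha$ such that
\[\rho(R_Y)=\varepsilon_Y\quad\text{and}\quad R_Y\notin H_Y.\]
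If $N$ has no largest cardinal, then $\varepsilon_Y=\alpha$, and such a level exists by the definition of $\mathcal S$. Otherwise $\varepsilon_Y$ is the largest cardinal of $N$, and we take a level that projects to it and contains a collapse of $\alpha$. In $V_1$, let $f(Y)$ be a real coding $R_Y$.

Suppose that the capturing principle holds in $V_1$. Choose a suitable $\theta$ large enough for $\mathcal S$ and $f$, with $W_\theta\|\kappa=N$. Write $W=W_\theta$, and take $\C$ from Lemma \ref{lem:embed}. We obtain a countable $Z\prec H(\chi)^{V_1}$ containing all these objects, and an $H_Z$-generic $g\subset\Col(\omega,\bar\theta)$, such that
\[Y=Z\cap X\in\mathcal S\quad\text{and}\quad R_Y\in H_Z[g].\]

Write $R=R_Y$ and $\varepsilon=\varepsilon_Y$. The ordinal $\varepsilon$ is a cardinal of both $W$ and $\bar W$, and $\bar W|\varepsilon=R|\varepsilon$. The map $\pi_Z$ is the identity below $\varepsilon$. So $\pi_Z\restriction\bar W$ and the identity on $R$ copy trees on $(\bar W,R,\varepsilon)$ to trees on $(W,R,\varepsilon)$. Since $R\lhd W$ projects to $\varepsilon$, the latter are simply normal trees on $W$.

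We may carry out the copying into a countable elementary substructure of $W$. As noted after Lemma \ref{lem:embed}, $W$ is countably iterable in $V_1$. Hence $(\bar W,R,\varepsilon)$ is iterable in $V_1$.

By Lemma \ref{lem:capture}, $H_Z[g]$ has a complete coiteration of this phalanx with $\bar W$. An extension of $V_1$ by $\Col(\omega,\theta)$ is also an extension of $V$ by that poset. So by elementarity, Lemma \ref{lem:phalanx}(1) holds in $H_Z[g]$, and gives
\[R\lhd\bar W.\]
Let $A\in\bar W$ be the subset of $\alpha=Y\cap\kappa$ coding $R$. Then $\pi_Z(A)$ is a subset of $\kappa$ in $W$, so it belongs to $Z\cap X=Y$. Its collapse is $A$. Thus $A\in H_Y$ and $R\in H_Y$, contrary to the choice of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Pass to the extension given by Lemma \ref{lem:prepare}. By Proposition \ref{prop:capturing}, the capturing principle holds in all of its generic extensions. If some construction has a stage that is not small, we have already found the required inner model. Otherwise, Proposition \ref{prop:final} shows that no base satisfies $(\dagger)$, and Proposition \ref{prop:dichotomy} gives the model.

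In both cases, a small stage has an active level with infinitely many Woodin cardinals below its critical point. By Theorem \ref{thm:iter}, $M_\omega^\sharp$ exists and is $(\omega_1+1)$-iterable. If the class forcing is sufficiently closed, this is already true in $V$. The hypothesis holds in every extension by $\Col(\omega,\nu)$, so the same conclusion holds there. The mouse and its strategy are unique, so by homogeneity $M_\omega^\sharp$ is fully iterable in $V$ and in all its generic extensions. Woodin's theorem then gives $L(\R)\models\mathrm{AD}$ in all of them; see \cite[\S7]{Out}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statement \ref{it:woodin} implies statements \ref{it:det}, \ref{it:LM} and \ref{it:abs}; see \cite{Lar,DMT}. By Propositions \ref{prop:easy} and \ref{prop:capturing}, each of these implies the equivalent statements \ref{it:psp} and \ref{it:capt}. By Theorem \ref{thm:lower}, the consistency of statement \ref{it:psp} implies that of statement \ref{it:woodin}.
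\end{proof}

Our argument produces pure extender models, and these need not capture a given universally Baire set. It therefore does not settle whether the equiconsistency of statements \ref{it:det} and \ref{it:psp} can be improved to an equivalence.

\begin{question}
Suppose that in every generic extension all universally Baire sets have the perfect set property. Must every universally Baire set be determined?
\end{question}

\end{document}
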